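\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand\ve{\varepsilon}
\newcommand\LL{{\mathbb L}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\bu{{\mathbf u}}
\newcommand{\mc}[1]{{\mathcal #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Free energy of a superdiffusive chain]{Non-equilibrium free energy of the boundary driven harmonic chain with momentum exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The large deviations of the energy profile are studied in the stationary state of a superdiffusive chain of oscillators between two Langevin baths at arbitrary temperatures. The limiting pressure is shown to exist, to be analytic, and to be characterized by an explicit non-local Hamilton--Jacobi equation. Its Legendre transform is the non-equilibrium free energy near the stationary profile, and at every profile when the baths are reflectionless.
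\end{abstract}

\keywords{Non-equilibrium free energy, Chain of oscillators, Large deviations, Fractional diffusion, Superdiffusion}
\subjclass{60K35, 60F10, 82C22, 35R11}

\maketitle

\section{Introduction}

One dimensional chains of oscillators which conserve momentum typically violate Fourier's law (\cite{D}). The reference model for a rigorous study of this anomaly is the harmonic chain perturbed by a noise conserving energy and momentum (\cite{BBO}). On the infinite line its energy spreads according to the fractional Laplacian $(-\Delta)^{3/4}$ (\cite{JKO}). For a chain of length $N$ between two heat baths, the stationary temperature profile and the current, of order $N^{-1/2}$, were obtained by non-rigorous arguments in \cite{LMP,CKMM,KBSKD}. A hydrodynamic limit for the mean energy of the open chain is the subject of recent work by Komorowski and Olla (\cite{KO}).

Our starting point is the article \cite{BJ} of Bernardin and Jim\'enez Oviedo, in which the exclusion process with long jumps is proposed as an effective model for such chains. The goal set there is a \textit{macroscopic fluctuation theory} for superdiffusive systems, and in particular the \textit{non-equilibrium free energy} of a superdiffusive chain, that is, the large deviation functional of its stationary state. For diffusive systems this functional solves a Hamilton--Jacobi equation (\cite{MFT,DLS}). Superdiffusive versions of the theory have since been developed for zero-range processes (\cite{BGJS}), Ginzburg--Landau dynamics (\cite{BC,BGM}) and L\'evy flights (\cite{BH}). In all these models the long jumps are part of the microscopic dynamics. In a chain the dynamics is local and the long jumps are an emergent effect of sound waves. We are not aware of a previous determination of the free energy in this situation.

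In this paper we treat the chain itself, with free or fixed ends and arbitrary bath temperatures. We prove that the pressure, i.e.\ the scaled logarithmic Laplace transform of the energy profile, converges in the whole interior of its domain. The limit is analytic and is the unique solution of a Hamilton--Jacobi equation. The Hamiltonian is explicit. It is neither quadratic nor of jump type: it is the log-Laplace transform of the flux of a Gaussian wave. We deduce the large deviation upper bound, and the matching lower bound on a set of profiles containing a uniform neighborhood of the stationary one. For reflectionless baths we prove the full large deviation principle. On the way we identify the stationary profile. For infinite baths it is given by the restricted fractional Laplacian, as conjectured in \cite{BJ}.

Given the times of the exchanges, the state of the chain is Gaussian with a random covariance matrix. We show that the pressure of this Gaussian measure has a hydrodynamic limit, which persists under any change of measure of exponential cost. Several ingredients have earlier sources. The representation as a mixture of Gaussians appears for velocity flips in \cite{BKLL}. The linear system for the temperatures is of the type found for self-consistent reservoirs in \cite{BLL}. Determinant formulas and Riccati equations are known tools for chains without bulk noise (\cite{KSD,JPS}). The idea that a large deviation function can be read from a self-averaging random covariance comes from quantum exclusion and inclusion processes (\cite{BBBH,BJSW}).

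Section \ref{sec:model} presents the model and the results. Section \ref{sec:HJ} defines the macroscopic equation and its discrete approximations. The theorems are proved in Section \ref{sec:proofs}, and three appendices contain the technical lemmas.

\section{Model and Results}
\label{sec:model}

Fix $\gamma,\lambda>0$ and two temperatures $T_\ell,T_r>0$. The smaller one is denoted by $T_-$ and the larger by $T_+$. The oscillator $x\in\{1-M,\dots,N+M\}$ has position $q_x$ and momentum $p_x$. With $r_x=q_{x+1}-q_x$, the energy is
$$\frac12\sum_xp_x^2+\frac12\sum_xr_x^2+\frac\kappa2\big(q_{1-M}^2+q_{N+M}^2\big).$$
We consider three settings, each with a \textit{reflection coefficient} $R$:
\begin{enumerate}[(a)]
\item free ends: $M=0$, $\kappa=0$ and $R=\big(\frac{1-\lambda}{1+\lambda}\big)^2$;
\item fixed ends: $M=0$, $\kappa>0$ and $R=1$;
\item infinite baths: $M=M_N$ is any sequence with $M_N/N\to\infty$, $\kappa=0$ and $R=0$.
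\end{enumerate}
A configuration $z$ is the list of the momenta and of the stretches $r_x$, completed in case (b) by $r_0=\sqrt\kappa\,q_1$ and $r_N=-\sqrt\kappa\,q_N$. Configurations form a Euclidean space $\Omega_N$, which in case (b) is a hyperplane of the coordinate space. The energy is $|z|^2/2$, and Hamilton's equations read $\dot z=Jz$ with $J$ antisymmetric.

The noise acts through \textit{channels} $x\in\{-M,\dots,N+M\}$, each carrying a unit vector $v_x$ and a rate $\lambda_x$. If $-M<x<N+M$ the channel is a \textit{bond}, with $v_x\cdot z=(p_{x+1}-p_x)/\sqrt2$ and $\lambda_x=2\gamma$. The two other channels are the \textit{ends}, for which $v_x\cdot z$ is the first or the last momentum and $\lambda_x=\lambda$. For a bond, $\sigma_x=1-2v_xv_x^T$ exchanges $p_x$ and $p_{x+1}$. Let $\Lambda_N=\{1,\dots,N-1\}$, and set $T_x=T_\ell$ for $x\le0$ and $T_x=T_r$ for $x\ge N$. The generator is
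\begin{equation*}
L_Nf=Jz\cdot\nabla f+\gamma\sum_{x\in\Lambda_N}[f(\sigma_xz)-f(z)]+\sum_{x\notin\Lambda_N}\lambda_x\big[T_x(v_x\cdot\nabla)^2f-(v_x\cdot z)\,v_x\cdot\nabla f\big].
\end{equation*}
Cases (a) and (b) are the usual chain with momentum exchange between two Langevin baths. In case (c) every exterior bond carries in addition a momentum conserving thermostat.

We denote by $\mu_N$ the unique invariant measure and by $\langle\cdot\rangle_N$ the corresponding expectation. The empirical energy measure and the mean current are
$$\pi^N=\frac1N\sum_{x\in\Lambda_N}e_x\,\delta_{x/N},\quad e_x=\frac{p_x^2+r_x^2}2,\qquad \mc J_N=\sum_{x\le0}\lambda_x\big(T_\ell-\langle(v_x\cdot z)^2\rangle_N\big).$$
The space $\mc M^+$ of finite positive measures on $[0,1]$ carries the weak topology.

For $k>0$ write $a=\gamma k^2$. Let $\mathfrak m_k(du)=(1-R)\delta_0(du)+a(1+Re^{-2au})du$ on $[0,1]$, and let $\check{\mathfrak m}_k$ be its image by $u\mapsto1-u$. Define
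\begin{equation}
\label{eq:E}
\mc E(f)=\int_0^\infty\frac{dk}{2\pi}\iint_{u<v}\frac{e^{-a(v-u)}}{1-R^2e^{-2a}}\,(f(u)-f(v))^2\,\mathfrak m_k(du)\,\check{\mathfrak m}_k(dv).
\end{equation}
Let $\bar T$ be the minimizer of $\mc E$ in $H^{3/4}(0,1)$ under the conditions $\bar T(0)=T_\ell$, $\bar T(1)=T_r$. We first need the typical behavior.

\begin{thm}
\label{thm:hydro}
In cases (a), (b) and (c), $\pi^N$ converges to $\bar T(u)du$ in probability under $\mu_N$, and $\sqrt N\,(T_\ell-T_r)\mc J_N\to\mc E(\bar T)$.
\end{thm}

\begin{rem}
If $R=0$ and $f$ is extended by its boundary values, then
$$\mc E(f)=\frac{3}{32\sqrt{\pi\gamma}}\iint_{\RR^2}\frac{(f(u)-f(v))^2}{|u-v|^{5/2}}\,du\,dv.$$
Thus $\bar T$ is the profile found in \cite{BJ} for the exponent $3/2$. The conjecture of \cite{BJ} does not specify the infinite baths, and Theorem \ref{thm:hydro} proves it for the baths (c). If $R=1$, $\mc E$ is the form of $(8\gamma)^{-1/2}(-\Delta_{\rm Neumann})^{3/4}$, and $\bar T-\frac{T_\ell+T_r}2$ is proportional to $\sum_{j\ \rm odd}j^{-3/2}\cos(\pi ju)$, as predicted in \cite{LMP}. The description by a reflection coefficient was proposed in \cite{CKMM,KBSKD}.\footnote{The boundary terms in the version of \cite{KO} that we consulted have a different dependence on $\lambda$. Our derivation is independent of that work.}
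\end{rem}

Let $\mc U=\{h\in C[0,1]\,;\,\max h<1/T_+\}$. Our main result is the following. The Hamiltonian $\mc H$ and the notion of solution are given in Section \ref{sec:HJ}.

\begin{thm}
\label{thm:pressure}
In cases (a) and (b), for every $h\in\mc U$ the limit
$$P(h)=\lim_{N\to\infty}\frac1N\log\Big\langle\exp\sum_{x\in\Lambda_N}h(\tfrac xN)\,e_x\Big\rangle_N$$
exists and is finite. If $h$ is continuous and $\max h>1/T_+$, the expectation is infinite for large $N$. The functional $P$ is convex and real analytic on $\mc U$, and its derivative $P'(h)$ is a bounded function on $[0,1]$. The Taylor series of $P$ at $0$ is the unique solution of
\begin{equation}
\label{eq:HJ}
\mc H\big(P'(h),h\big)=0,
\end{equation}
and its coefficients are given by the recursion (\ref{eq:rec}).
\end{thm}

The non-equilibrium free energy is the Legendre transform
$$\mc F(\pi)=\sup_{h\in\mc U}\{\langle\pi,h\rangle-P(h)\},\qquad\pi\in\mc M^+.$$
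In the variable $\theta=P'(h)$, equation (\ref{eq:HJ}) takes the familiar form $\mc H(\theta,\delta\mc F/\delta\theta)=0$.

\begin{thm}
\label{thm:LDP}
In cases (a) and (b), $\mc F$ has compact level sets and the following holds.
\begin{enumerate}[(i)]
\item For every closed set $Z\subset\mc M^+$, $\limsup_N\frac1N\log\mu_N(\pi^N\in Z)\le-\inf_Z\mc F$.
\item There is $\ve_0>0$ with the following property. If $\pi=\theta(u)du$, where $\|\theta-\bar T\|_{L^\infty}\le\ve_0$ or $\theta\in P'(\mc U)$, then for every open set $O\ni\pi$,
\begin{equation}
\label{eq:lower}
\liminf_{N\to\infty}\frac1N\log\mu_N(\pi^N\in O)\ge-\mc F(\pi).
\end{equation}
\item In case (a) with $\lambda=1$, (\ref{eq:lower}) holds for all $\pi\in\mc M^+$. Thus $\pi^N$ satisfies the full large deviation principle with speed $N$ and rate function $\mc F$.
\end{enumerate}
\end{thm}

\begin{rem}
In (iii), the profiles outside $P'(\mc U)$ are produced by storing the excess energy in a macroscopic sound wave emitted by the hot bath. When $R>0$ we do not know whether (\ref{eq:lower}) holds for all profiles. We do not obtain a closed formula for $P$.
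\end{rem}

\section{The stationary Hamilton--Jacobi equation}
\label{sec:HJ}

We use the following facts (\cite{LM}, Chapter 1). The space $H^{3/4}(0,1)$ embeds in $C^{1/4}[0,1]$. The space $C_c^\infty(0,1)$ is dense in the subspace $H_0^{3/4}$ of functions vanishing at $0$ and $1$, and on this subspace $\int f^2(u(1-u))^{-3/2}du\le C\|f\|^2_{H^{3/4}}$. The bulk kernel of $\mc E$ is comparable to $|u-v|^{-5/2}$, and its boundary kernels are at most $Cu^{-3/2}$ and $C(1-u)^{-3/2}$. Hence $\mc E$ is equivalent to the squared $H^{3/4}$ seminorm.

Let $-\LL$ be the self-adjoint operator of the form $(\mc E,H_0^{3/4})$ in $L^2(0,1)$. Let $(\phi_i)$ be an orthonormal basis with $\LL\phi_i=-E_i\phi_i$, $E_i>0$, and let $\mc V$ be its linear span. Every bounded function is an $L^1$ limit of a uniformly bounded sequence in $\mc V$.

The Hamiltonian is built from waves bouncing between the two ends, whose trajectories we unfold on $\RR$. Functions on $[0,1]$ are extended to even $2$-periodic functions. Let $\vartheta_j=T_\ell$ for even $j$ and $\vartheta_j=T_r$ for odd $j$. For a bounded profile $\theta$, $a=\gamma k^2$ and $v\le u$, set
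\begin{equation*}
\begin{split}
\mathsf t_k(v,u)&=e^{-a(u-v)}R^{\#(\ZZ\cap(v,u))}\qquad(0^0=1),\\
I_k(u)&=\int_{-\infty}^ua\,\mathsf t_k(v,u)\,\theta(v)\,dv+(1-R)\sum_{j<u}\mathsf t_k(j,u)\,\vartheta_j,\\
\mathsf G_k(u,v)&=\mathsf G_k(v,u)=I_k(v)\,\mathsf t_k(v,u)^{1/2}.
\end{split}
\end{equation*}
These are the attenuation, the intensity and the covariance of a Gaussian wave $\psi_k$ of wave number $k/\sqrt N$, radiated by a medium at temperature $\theta$. For $n\ge2$ and $h\in C_c^\infty(0,1)$, with $u_{n+1}=u_1$, let
\begin{equation}
\label{eq:Hn}
\mc H_n(\theta,h)=\frac1n\int_0^\infty\frac{dk}{2\pi}\int_{[0,2]\times\RR^{n-1}}\prod_{i=1}^nh'(u_i)\,\mathsf G_k(u_i,u_{i+1})\,du_1\cdots du_n .
\end{equation}
For each $k$ this is the term of order $n$, per period, of the log-Laplace transform of $\int h'|\psi_k|^2$. The next lemma is proved in Appendix \ref{app:B}.

\begin{lem}
\label{lem:H}
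For bounded, possibly complex, $\theta$ the integral over $k$ converges. The symmetric $n$-linear form associated to $\mc H_n(\theta,\cdot)$ is bounded by
\begin{equation}
\label{eq:Hbound}
\big(2\max(\|\theta\|_{L^\infty},T_+)\big)^n\,\mc E(h_1)^{1/2}\mc E(h_2)^{1/2}\prod_{i\ge3}\|h_i\|_{L^\infty},
\end{equation}
and so extends to $H_0^{3/4}$. It is continuous in $\theta$ for bounded $L^1$ convergence.
\end{lem}

Fix $\beta=1/(16T_+)$. For $|\theta|\le2T_+$ and $h\in\mc V$ with $\|h\|_{L^\infty}<\beta$, the Hamiltonian is
\begin{equation}
\label{eq:H}
\mc H(\theta,h)=\int_0^1(\theta-\bar T)\,\LL h\,du+\sum_{n\ge2}\mc H_n(\theta,h).
\end{equation}

\begin{rem}
For $R=0$ we have
$$\mc H_2(\theta,h)=\int_0^\infty\frac{dk}{2\pi}\iint_{0<u<v<1}h'(u)h'(v)\,e^{-a(v-u)}\big[I_k(u)^2+I_k(-v)^2\big]du\,dv.$$
Long jumps with the same kernel and with mobility $\theta(u)\theta(v)$ would give the bracket $2I_k(u)I_k(-v)$, and the mobility of the exclusion process would give $I_k(u)+I_k(-v)-2I_k(u)I_k(-v)$. So the chain shares its stationary profile with the model of \cite{BJ} but not its Hamiltonian, and the difference goes beyond the single site statistics.
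\end{rem}

\begin{definition}
A series $P(h)=\sum_{n\ge1}P_n(h,\dots,h)$ is admissible if the $P_n$ are symmetric $n$-linear forms on $L^\infty(0,1)$ such that
\begin{equation}
\label{eq:adm}
|P_n(h_1,\dots,h_n)|\le n^{-1}T_+^n\,\|h_1\|_{L^1}\prod_{i\ge2}\|h_i\|_{L^\infty}.
\end{equation}
Its derivative $P'(h)\in L^\infty$ is defined by $\int gP'(h)=\sum_nnP_n(g,h,\dots,h)$. A solution of (\ref{eq:HJ}) is an admissible series satisfying (\ref{eq:HJ}) for all $h\in\mc V$ with $\|h\|_{L^\infty}<\beta$.
\end{definition}

An admissible series is determined by its \textit{coordinates} $P_n(\phi_{i_1},\dots,\phi_{i_n})$. We use the metrizable topology of coordinatewise convergence. The coefficient of $\ve^n$ in $\sum_{j\ge2}\mc H_j(P'(\ve h),\ve h)$ is a homogeneous polynomial of degree $n$ in $h$. Let $\mc S_n[P]$ be its symmetric $n$-linear form. It depends only on $P_1,\dots,P_{n-1}$.

\begin{prop}
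\label{prop:uniq}
Let $(P_t)_{t\le0}$ be a continuous family of admissible series such that
\begin{equation}
\label{eq:HJt}
P_t(h)-P_s(h)=\int_s^t\mc H\big(P'_\tau(h),h\big)\,d\tau
\end{equation}
for $s<t\le0$ and $h\in\mc V$ with $\|h\|_{L^\infty}<\beta$. Then $P_t$ does not depend on $t$, and its coefficients are determined by
\begin{equation}
\label{eq:rec}
P_1(h)=\int_0^1\bar Th\,du,\qquad P_n(\phi_{i_1},\dots,\phi_{i_n})=\frac{\mc S_n[P](\phi_{i_1},\dots,\phi_{i_n})}{E_{i_1}+\dots+E_{i_n}}.
\end{equation}
In particular (\ref{eq:HJ}) has at most one solution.
\end{prop}

\begin{proof}
Replace $h$ by $\ve h$. By Lemma \ref{lem:H} the integrand is holomorphic and uniformly bounded in $|\ve|<1$, so we may identify powers of $\ve$ and polarize. The coordinate $y(t)=P_{t,n}(\phi_{i_1},\dots,\phi_{i_n})$ then solves $\dot y=-(E_{i_1}+\dots+E_{i_n})y+f(t)$. Here $f=E_{i_1}\int\bar T\phi_{i_1}$ if $n=1$, and $f=\mc S_n[P_t](\phi_{i_1},\dots,\phi_{i_n})$ if $n\ge2$. By induction on $n$, $f$ is constant. The only solution bounded on $(-\infty,0]$ is the constant one.
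\end{proof}

We now introduce the discrete counterparts of $\mc E$ and $\mc H$. Functions on $\Lambda_N$ are identified with step functions on $[0,1]$, and continuous functions are sampled at the points $x/N$. A function of the channels also denotes a diagonal matrix, and $(\delta_x)$ is the canonical basis of the channel space. Constants $c,C>0$ do not depend on $N$, which is assumed large.

Let $b$ be the matrix with columns $b_x=\sqrt{2\lambda_x}\,v_x$, and set
$$A=J-\tfrac12bb^T,\qquad A_0=J-\sum_{x\notin\Lambda_N}\lambda_xv_xv_x^T.$$
Both matrices are \textit{stable}, i.e.\ their eigenvalues have negative real part. Indeed, an eigenvector for any other eigenvalue is an eigenvector of $J$ whose first momentum vanishes, and the equations of motion force it to be zero. Since $A+A^T=-bb^T$,
\begin{equation}
\label{eq:iso}
\int_0^\infty|b^Te^{tA}z|^2dt=\int_0^\infty|b^Te^{tA^T}z|^2dt=|z|^2,
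\end{equation}
and the \textit{scattering matrix} $S(\omega)=1-b^T(i\omega-A)^{-1}b$ is unitary for $\omega\in\RR$. Reversing the momenta shows that it is symmetric. Define the conductances
$$c_{xy}=\frac12\int_0^\infty(b_x\cdot e^{tA}b_y)^2dt=\frac1{4\pi}\int_\RR|(S-1)_{xy}|^2d\omega,$$
which satisfy $\sum_yc_{xy}=\lambda_x$, and
$$(\mc Kf)_x=\sum_yc_{xy}(f_y-f_x),\qquad\mc E_N(f)=\frac12\sum_{x,y}c_{xy}(f_y-f_x)^2.$$
Let $\LL_N$ be the operator $N^{3/2}\mc K$ on $\Lambda_N$ with zero exterior values. The next two lemmas are also proved in Appendix \ref{app:B}.

\begin{lem}
\label{lem:dir}
Let $f^N\to f$ weakly in $L^2$. Let $g^N$ solve $-N^{3/2}\mc Kg^N=f^N$ on $\Lambda_N$, with $g^N_x=g_\ell$ for $x\le0$ and $g^N_x=g_r$ for $x\ge N$. Then $g^N$ converges uniformly to the minimizer $g$ of $\mc E(g)-2\int fg$ with boundary values $g_\ell,g_r$. Moreover $\sqrt N\mc E_N(g^N-\varphi)\to\mc E(g-\varphi)$ for all $\varphi\in C_c^\infty(0,1)$.
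\end{lem}

It follows that $\LL_N^{-1}\to\LL^{-1}$ in operator norm on $L^2$, and hence $e^{t\LL_N}\to e^{t\LL}$ in operator norm for every $t>0$.

\begin{lem}
\label{lem:K}
Assume (a) or (b). For $h\in\mc V$ let $h^N=\LL_N^{-1}\LL h$ and $K=S^*h^NS-h^N$. For a vector $\bu$ indexed by the channels, let $[\bu]^2=\frac1{4\pi}\int_\RR|K\bu|^2d\omega$.
\begin{enumerate}[(i)]
\item We have $\sum_x[\delta_x]^2\le CN^{-1/2}$ and $\sum_{x=1}^{N-2}[\delta_{x+1}-\delta_x]^2=o(N^{-1/2})$. The step functions $x\in\Lambda_N\mapsto N^{3/2}[\delta_x]^2$ are uniformly integrable.
\item Let $\|h\|_{L^\infty}<\beta$, and let $\theta$ be continuous with $|\theta|\le2T_+$. Set $\theta_x=\theta(x/N)$ on $\Lambda_N$, $\theta_0=T_\ell$ and $\theta_N=T_r$. Then
$$\lim_{N\to\infty}-\frac{\sqrt N}{4\pi}\int_\RR\log\det(1-K\theta)\,d\omega=\mc H(\theta,h).$$
\end{enumerate}
\end{lem}

\section{Proofs}
\label{sec:proofs}

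We begin by writing $\mu_N$ as a mixture of Gaussian measures and by proving Theorem \ref{thm:hydro}. A Riccati equation then provides correctors for the logarithm of the conditional Laplace transform (Lemma \ref{lem:corr}). Its drift is closed by a replacement lemma (Lemma \ref{lem:repl}). This yields superexponential concentration of the conditional pressure (Proposition \ref{prop:main}), from which the two main theorems follow.

For matrices, $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and Hilbert--Schmidt norms. For sequences of matrices or vectors, $X\approx Y$ means $\|X-Y\|_2^2=o(N)$. If $M=0$ then $\dim\Omega_N\le2N$, so this implies $\|X-Y\|_1=o(N)$. We write $Q_B(z)=\frac12z\cdot Bz$. For $g:\Lambda_N\to\RR$, the symmetric matrix $\hat g$ is defined by $Q_{\hat g}=\sum_xg_xe_x$. In case (b), matrices on $\Omega_N$ are extended by zero to the coordinate space when coordinates are used. Then $\hat g$ is diagonal up to a term of rank at most two.

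\subsection{The stationary state}

Condition on the Poisson clocks which drive the exchanges. The dynamics becomes linear with additive Gaussian noise. Its propagator $U(t,s)$ is a product of reflections $\sigma_x$ and contractions $e^{\tau A_0}$. Since $A_0$ is stable and there are arbitrarily long intervals without rings, $U(t,s)\to0$ a.s.\ as $s\to-\infty$. Hence $\mu_N$ exists, is unique, and is the mixture of the centered Gaussian measures with random covariance $\Gamma_0$, where
$$\Gamma_t=\int_{-\infty}^tU(t,s)\sum_{x\notin\Lambda_N}T_x\,b_xb_x^T\,U(t,s)^T\,ds.$$
If all the $T_x$ are replaced by $1$ the integral is the identity. Therefore
\begin{equation}
\label{eq:bounds}
T_-\le\Gamma_t\le T_+,\qquad\Gamma_t^{-1}\le\frac{T_++T_--\Gamma_t}{T_+T_-}.
\end{equation}
The process $(\Gamma_t)$ is a stationary Markov process, which jumps to $\sigma_x\Gamma\sigma_x$ at rate $\gamma$ for each $x\in\Lambda_N$. We denote its law by $\PP$, its generator by $\mc G$ and its mean by $\bar\Gamma$.

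For symmetric $B$ let $w_x=Bv_x-(v_x\cdot Bv_x)v_x$ if $x\in\Lambda_N$, and $w_x=Bv_x$ otherwise. Let $\mc D(B)=\sum_x\lambda_x|w_x|^2$ and
\begin{equation}
\label{eq:L}
\begin{split}
\mc LB&=BJ-JB-\sum_x\lambda_x(v_xw_x^T+w_xv_x^T)\\
&=A^TB+BA+\sum_{x\in\Lambda_N}(v_x\cdot Bv_x)\,b_xb_x^T.
\end{split}
\end{equation}
Since $\sigma_xB\sigma_x-B=-2(v_xw_x^T+w_xv_x^T)$ for $x\in\Lambda_N$, we have
\begin{equation}
\label{eq:LQ}
L_NQ_B=Q_{\mc LB}+\sum_{x\notin\Lambda_N}\lambda_xT_x\,v_x\cdot Bv_x .
\end{equation}
The semigroup $e^{t\mc L}B=\EE[U(t,0)^TBU(t,0)]$ contracts $\|\cdot\|$ and $\|\cdot\|_2$. From $\tr(B\mc LB)=-2\mc D(B)$ we get
\begin{equation}
\label{eq:diss}
\int_0^\infty\mc D(e^{t\mc L}B)\,dt\le\tfrac14\|B\|_2^2.
\end{equation}

Finally, for a function $f$ of the channels, let
$$\Pi_x=\int_0^\infty e^{tA}b_xb_x^Te^{tA^T}dt,\qquad B[f]=\int_0^\infty e^{tA^T}bfb^Te^{tA}dt .$$
By (\ref{eq:iso}), $\sum_x\Pi_x=1$ and $\|B[f]\|\le\max|f|$. By the definition of the conductances,
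\begin{equation}
\label{eq:Bf}
\lambda_y\,v_y\cdot\Pi_xv_y=c_{xy},\qquad\lambda_x\big(v_x\cdot B[f]v_x-f_x\big)=(\mc Kf)_x.
\end{equation}

\begin{lem}
\label{lem:loc}
We have $\tr\Pi_x\le C$ for $x\in\Lambda_N$. Let $\chi_{xy}=\frac12\tr(\hat\delta_y\Pi_x)$ for $y\in\Lambda_N$. There is a probability $\chi$ on $\ZZ$ such that $\sum_x|\chi_{xy}-\chi(x-y)|\to0$, uniformly in $N$, as the distance from $y$ to the ends tends to infinity.
\end{lem}

\begin{proof}
Let $z(t)=e^{tA}b_x=(p,r)$, so that $\tr\Pi_x=\int_0^\infty|z|^2dt$, and let $Z=A^{-1}z$. The momentum part $q$ of $Z$ is a position vector for $z$, and $\dot q=p$. Thus $\frac d{dt}|Z|^2=-|b^TZ|^2\le-c|r|^2$. The vector $Z(0)$ is $-\sqrt{2\gamma}$ times the projection on $\Omega_N$ of the unit vector of the coordinate $r_x$. So $\int|r|^2dt\le C$ and $q(0)=0$. Integrating $\frac d{dt}(q\cdot p+\frac14|b^TZ|^2)=|p|^2-|r|^2$ gives $\int|p|^2dt=\int|r|^2dt$.

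Next, $\chi_{xy}$ is the average of $\int_0^\infty(b_x\cdot e^{tA^T}z)^2dt$ over the unit vectors $z$ of the coordinates $p_y$ and $r_y$. In particular $\sum_x\chi_{xy}\le1$. Define $\chi(x-y)$ by the same formula for the chain on $\ZZ$ with all bonds damped. There every non-zero Fourier mode decays, so (\ref{eq:iso}) holds and $\chi$ has mass one. As $A$ is bounded and of finite range, the integrals over bounded time intervals converge to those of the infinite chain. So $\liminf\chi_{y+j,y}\ge\chi(j)$ for each $j$, and Scheff\'e's argument concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hydro}]
Let $T^N_x=v_x\cdot\bar\Gamma v_x$ on $\Lambda_N$ and $T^N_x=T_x$ elsewhere. By (\ref{eq:LQ}) and stationarity, $A\bar\Gamma+\bar\Gamma A^T+bT^Nb^T=0$, that is,
\begin{equation}
\label{eq:mean}
\bar\Gamma=\sum_xT^N_x\,\Pi_x .
\end{equation}
By (\ref{eq:Bf}), $(\mc KT^N)_x=\lambda_x(v_x\cdot\bar\Gamma v_x-T_x^N)$. Hence $\mc KT^N=0$ on $\Lambda_N$ and $\mc E_N(T^N)=(T_\ell-T_r)\mc J_N$. Lemma \ref{lem:dir} gives the limit of the current and the uniform convergence $T^N\to\bar T$. By Lemma \ref{lem:loc}, the bounded functions $\langle e_y\rangle_N=\sum_x\chi_{xy}T^N_x$ converge to $\bar T$ in $L^2$.

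Given $\Gamma_0$, the variable $Q_B$ has mean $\frac12\tr(B\Gamma_0)$ and variance at most $T_+^2\|B\|_2^2$. The process $\tr\big((e^{-t\mc L}B)(\Gamma_t-\bar\Gamma)\big)$, $t\le0$, is a martingale vanishing at $-\infty$. Its jump at a ring of $x$ is at most $4T_+|w_x|$, with $w_x$ computed from $e^{-t\mc L}B$. By (\ref{eq:diss}), the variance of $Q_B$ under $\mu_N$ is at most $C\|B\|_2^2$. Taking $B=\hat h/N$ ends the proof.
\end{proof}

\subsection{Correctors}

From now on we assume (a) or (b). For $T_-\le\Gamma\le T_+$ and $B<1/T_+$, the log-Laplace transform of $Q_B$ under the Gaussian measure of covariance $\Gamma$ is
$$\Phi(B,\Gamma)=-\tfrac12\log\det(1-B\Gamma).$$
The tilted measure has covariance $\Sigma=(\Gamma^{-1}-B)^{-1}$. If $\|B\|\le2\beta$ then $T_-/2\le\Sigma\le\frac87T_+$. We set $\xi_x=v_x\cdot\Sigma v_x$ on $\Lambda_N$ and $\xi_x=T_x$ at the ends. The jump of $\Phi(B,\cdot)$ at a ring of $x$ is denoted by $j_x$. Cut $\Lambda_N$ into blocks of length $l$, the last one possibly shorter, and let $\av_l$ be the operator of averaging over blocks.

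In the next lemma $\theta$ is a guess for the profile $\xi$.

\begin{lem}
\label{lem:corr}
Let $h\in\mc V$ with $\|h\|_{L^\infty}<\beta$, and let $\theta$ be continuous with values in $[T_-/2,2T_+]$. There are symmetric matrices $B=B_N$ such that
\begin{equation}
\label{eq:corr0}
\|B\|\le\beta,\qquad B\approx\hat h,\qquad\mc D(B)+\|\mc LB\|_1\le CN^{-1/2}.
\end{equation}
Uniformly in $\Gamma$, they satisfy $\sum_xj_x^2=o(N^{-1/2})$ and, for all $\eta>0$ and $l\ge1$,
\begin{equation}
\label{eq:corr}
\big|\sqrt N\,\mc G\Phi(B,\Gamma)-\mc H(\theta,h)\big|\le\eta+C_\eta\|\av_l\xi-\theta\|_{L^1}+o(1).
\end{equation}
The constant $C_\eta$ does not depend on $\theta$ or $l$.
\end{lem}

\begin{proof}
We use the notation of Lemma \ref{lem:K}. By Lemma \ref{lem:dir}, $h^N\to h$ uniformly, so $|h^N|\le\beta$.

\textit{Step 1: the Riccati equation.} Let
$$\mc R(B)=A^TB+BA+bh^Nb^T+W\theta W^T,\qquad W=Bb-bh^N.$$
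If $Bz=tz$, then
\begin{equation}
\label{eq:sign}
z\cdot\mc R(B)z=-\sum_x(b_x\cdot z)^2\,(t-h^N_x)\big(1-\theta_x(t-h^N_x)\big).
\end{equation}
This is non-positive for $t=\beta$ and non-negative for $t=-\beta$. So at each point of the compact convex set $\{\|B\|\le\beta\}$, $\mc R(B)$ belongs to the tangent cone. By Brouwer's theorem some $B$ in this set is the projection of $B+\mc R(B)$ on it. Then $\mc R(B)$ is also in the normal cone, so $\mc R(B)=0$. We fix such a $B$.

The matrix $\tilde A=A+b\theta W^T$ is stable. Indeed $Y=2\beta-B$ is positive, and by (\ref{eq:sign})
$$\tilde A^TY+Y\tilde A+Yb\theta b^TY=\mc R(2\beta)\le-\tfrac\beta2\,bb^T.$$
If $\tilde Az=sz$ with $\re s\ge0$, this gives $b^Tz=b^TYz=0$. Hence $W^Tz=0$ and $Az=sz$, so $z=0$.

\textit{Step 2: factorization.} Let $F(\omega)=W^T(i\omega-A)^{-1}b$. Multiply $\mc R(B)=0$ on the right by $(i\omega-A)^{-1}b$ and on the left by the adjoint of this matrix. This gives
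\begin{equation}
\label{eq:fact}
K=F+F^*-F^*\theta F,\qquad\text{so that}\qquad1-K\theta=(1-F^*\theta)(1-F\theta).
\end{equation}
We have $\det(1-F\theta)=\det(i\omega-\tilde A)/\det(i\omega-A)$. Also $\int\log\frac{|i\omega-s|^2}{1+\omega^2}d\omega=2\pi(|\re s|-1)$ as a principal value. Since $A$ and $\tilde A$ are stable, we obtain, with $d_x=v_x\cdot Bv_x-h_x^N$,
\begin{equation}
\label{eq:logdet}
-\frac1{4\pi}\int_\RR\log\det(1-K\theta)\,d\omega=\frac12\tr(\tilde A-A)=\sum_x\lambda_x\theta_xd_x .
\end{equation}

\textit{Step 3: estimates.} Since $\|\theta^{1/2}K\theta^{1/2}\|\le1/4$, (\ref{eq:fact}) shows that $1-\theta^{1/2}F\theta^{1/2}$ has singular values in $[\frac12,2]$. So $1-F^*\theta$ and its inverse are bounded uniformly in $\omega$, $N$ and $\theta$. By (\ref{eq:fact}) again,
$$(1-F^*\theta)^{-1}K\bu=F\bu+\tilde F^*\bu,\qquad\tilde F=F(1-\theta F)^{-1}=W^T(i\omega-\tilde A)^{-1}b.$$
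For a fixed vector $\bu$, the two terms on the right are Fourier transforms of functions supported on opposite half-lines. They are therefore orthogonal in $L^2(d\omega)$. Using also $F^*\bu=K\bu-(1-F^*\theta)F\bu$ and (\ref{eq:iso}), we get
\begin{equation}
\label{eq:FW}
\int_\RR|F\bu|^2d\omega\le C[\bu]^2,\qquad|W\bu|^2=\frac1{2\pi}\int_\RR|F^*\bu|^2d\omega\le C[\bu]^2.
\end{equation}
The Riccati equation says that $B=B[h^N]+\int_0^\infty e^{tA^T}W\theta W^Te^{tA}dt$. With (\ref{eq:Bf}) and (\ref{eq:L}) it gives, for $x\in\Lambda_N$,
\begin{equation}
\label{eq:d}
\begin{split}
\lambda_xd_x&=N^{-3/2}(\LL h)(\tfrac xN)+\frac1{4\pi}\int_\RR|\theta^{1/2}F\delta_x|^2d\omega,\\
\mc LB&=\sum_{y\in\Lambda_N}d_y\,b_yb_y^T-W\theta W^T .
\end{split}
\end{equation}
The column $W_x$ equals $\sqrt{2\lambda_x}(w_x+d_xv_x)$ on $\Lambda_N$ and $\sqrt{2\lambda_x}\,w_x$ at the ends. By (\ref{eq:FW}) and Lemma \ref{lem:K} (i),
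\begin{equation}
\label{eq:W}
\sum_x|W_x|^2+\sum_{x\in\Lambda_N}|d_x|\le CN^{-1/2},\qquad\sum_{x=1}^{N-2}|w_{x+1}-w_x|^2=o(N^{-1/2}).
\end{equation}
This proves the last bound in (\ref{eq:corr0}). Then $B\approx\hat h$ follows from Lemma \ref{lem:relax} (i) below.

\textit{Step 4: the drift.} Let $m_x=v_x\cdot\Sigma w_x$. For a fixed vector $w$ we have $\sum_x(v_x\cdot\Sigma w)^2\le C|w|^2$. Freezing $w_x$ on each block of length $l$, we get
$$\sum_{x\in\Lambda_N}m_x^2\le\frac Cl\sum_x|w_x|^2+Cl^2\sum_{x=1}^{N-2}|w_{x+1}-w_x|^2.$$
(A short last block is merged with the previous one.) As $l$ is arbitrary, this sum is $o(N^{-1/2})$. Moreover $\sum_x|w_x|^3=O(N^{-3/4})$. Lemma \ref{lem:gen} now gives the bound on the jumps. Combined with (\ref{eq:LQ}), (\ref{eq:d}) and (\ref{eq:W}), it also gives
$$\mc G\Phi=\sum_x\lambda_x\theta_xd_x+\sum_{x\in\Lambda_N}(\xi_x-\theta_x)\,y_x+o(N^{-1/2}),\qquad y_x=\lambda_xd_x+\tfrac12W_x\cdot\Sigma W_x .$$
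After multiplication by $\sqrt N$ the first sum tends to $\mc H(\theta,h)$, by (\ref{eq:logdet}) and Lemma \ref{lem:K} (ii). By (\ref{eq:FW}), (\ref{eq:d}), the continuity of $\LL h$ and the Cauchy--Schwarz inequality,
$$|y_x|\le C\big(N^{-3/2}+[\delta_x]^2\big),\qquad\sum_{x=1}^{N-2}|y_{x+1}-y_x|=o(N^{-1/2}).$$
The second bound allows us to replace $\xi$ by $\av_l\xi$. The first one and uniform integrability then give (\ref{eq:corr}).
\end{proof}

\subsection{Replacement lemma}

The following deterministic statement is proved in Appendix \ref{app:C}.

\begin{lem}
\label{lem:relax}
\begin{enumerate}[(i)]
\item If $G=G_N$ is symmetric, $\|G\|\le C$ and $\mc LG\approx0$, then $G\approx\hat g$ with $g_x=v_x\cdot Gv_x$.
\item Let $\ve>0$. Uniformly in $f:\Lambda_N\to[-1,1]$, the matrix $G=\sum_xf_xv_xv_x^T$ satisfies $e^{\ve N^{3/2}\mc L}G\approx\hat g$ with $g=\frac12e^{\ve\LL_N}f$.
\end{enumerate}
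\end{lem}

We now speed up the process $(\Gamma_t)_{t\le0}$ by $N^{3/2}$, without changing the notation. Let $\QQ_N$ be probability measures with $d\QQ_N/d\PP\le e^{C_0N}$ for some constant $C_0$. Let $B$ be given by Lemma \ref{lem:corr}, and let $\Sigma_t$ and $\xi(t)$ be associated to $(B,\Gamma_t)$. For $\ve=1/l$ define
$$\varrho_x(t)=\tfrac12\tr\big(\hat\delta_x(\Sigma_t-\bar\Gamma)\big),\qquad X_t=\big\|\av_l\big(\xi(t)-T^N-e^{\ve\LL_N}\varrho(t-\ve)\big)\big\|_{L^1}.$$

\begin{lem}
\label{lem:repl}
For every integer $t_0\ge1$ there is $C$ such that, for all large $l$,
$$\limsup_{N\to\infty}\ \EE_{\QQ_N}\int_{-t_0}^0X_t\,dt\le C\sqrt\ve .$$
\end{lem}

\begin{proof}
Let $f$ run over the functions $\Lambda_N\to\{\pm1\}$ which are constant on blocks. There are at most $2^{\ve N+1}$ of them. Let $G_s=e^{sN^{3/2}\mc L}\sum_xf_xv_xv_x^T$, so that $\|G_s\|\le2$. By Lemma \ref{lem:relax} (ii),
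$$NX_t=\max_f\big\{\tr\big(G_0(\Sigma_t-\bar\Gamma)\big)-\tr\big(G_\ve(\Sigma_{t-\ve}-\bar\Gamma)\big)\big\}+o(N).$$
Let $\bar\Phi(B,\Gamma)=\Phi(B,\Gamma)-\frac12\tr(B\bar\Gamma)$ and $B_s=B+\sqrt\ve\,G_{t-s}$. For large $l$ we have $\|B_s\|\le2\beta$. Denote by $\Delta_f$ the increment of $\bar\Phi(B_s,\Gamma_s)$ between $s=t-\ve$ and $s=t$, and by $\Delta_0$ that of $\bar\Phi(B,\Gamma_s)$. By Taylor's formula, for large $N$,
$$\tfrac12\sqrt\ve\,NX_t\le\max_f(\Delta_f-\Delta_0)+C\ve N .$$

We have $\partial_sB_s+N^{3/2}\mc LB_s=N^{3/2}\mc LB$. By Lemma \ref{lem:gen}, the drift of $\bar\Phi(B_s,\Gamma_s)$ is bounded by $CN^{3/2}(\|\mc LB\|_1+\mc D(B_s))$. Its jumps are bounded, and their squares sum to at most $C\mc D(B_s)$. By (\ref{eq:corr0}) and (\ref{eq:diss}),
$$N^{3/2}\int_{t-\ve}^t\big(\|\mc LB\|_1+\mc D(B_s)\big)ds\le C\ve N .$$
The exponential martingale therefore shows that, under $\PP$ and given the past up to time $t-\ve$, the expectations of $e^{2\Delta_f}$ and $e^{-2\Delta_0}$ are at most $e^{C\ve N}$. By the Cauchy--Schwarz inequality and a sum over $f$, the same holds for $\exp(\frac12\sqrt\ve NX_t)$.

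Apply this successively at the times $t-i\ve$, $0\le i<t_0l$. By Jensen's inequality and the bound on $d\QQ_N/d\PP$,
$$\tfrac12\sqrt\ve\;\EE_{\QQ_N}\sum_iX_{t-i\ve}\le C_0+Ct_0 .$$
It remains to integrate over $t\in(-\ve,0]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pressure}}

The conditional pressure is $P^N_t(h)=N^{-1}\Phi(\hat h,\Gamma_t)$. Its Taylor series is $\sum_n\frac1{2nN}\tr(\hat h\Gamma_t)^n$. By (\ref{eq:bounds}) the coefficients satisfy (\ref{eq:adm}), with a Riemann sum in place of the $L^1$ norm. Hence the coordinates of $P_t^N$ are bounded, and every limit point is an admissible series. Convergence of the coordinates implies convergence of the coefficients at all continuous arguments. It also implies weak $L^2$ convergence of the derivative at any continuous $h$ with $\|h\|_{L^\infty}<\beta$.

\begin{prop}
\label{prop:main}
Equation (\ref{eq:HJ}) has a solution $P$. For every neighborhood $\mc N$ of $P$ in the coordinatewise topology,
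$$\lim_{N\to\infty}\frac1N\log\PP\big(P^N_0\notin\mc N\big)=-\infty .$$
\end{prop}

\begin{proof}
Let $\QQ_N$ be as above, and let $h,\theta,B$ be as in Lemma \ref{lem:corr}. Since $B\approx\hat h$, for $-t_0\le s<t\le0$ we have
\begin{equation}
\label{eq:dynkin}
P_t^N(h)-P_s^N(h)=\int_s^t\sqrt N\,\mc G\Phi(B,\Gamma_\tau)\,d\tau+\frac{\mathsf M_t-\mathsf M_s}N+o(1).
\end{equation}
Here $\mathsf M$ is a $\PP$-martingale started from $0$ at time $-t_0$. Its jumps are bounded and its predictable variation is uniformly $o(N)$. So $\PP(\sup|\mathsf M|>\eta N)\le2e^{-m\eta N+o(N)}$ for all $m,\eta>0$. Thus $\mathsf M/N$ vanishes in $\QQ_N$-probability.

By (\ref{eq:corr}) the integrand in (\ref{eq:dynkin}) is bounded. Each coordinate of $P^N_t$ is approximated uniformly by finite differences of values $P_t^N(h)$ with $h\in\mc V$ small. Hence under $\QQ_N$ the processes $(P^N_t)_{t\le0}$ are tight. Any limit $(P_t)$ is continuous, and $t\mapsto P_t(h)$ is Lipschitz. The profile $\theta_t=P'_t(h)$ takes its values in $[T_-/2,2T_+]$.

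Insert (\ref{eq:corr}) in (\ref{eq:dynkin}). Recall that $T^N$ and $\langle e_\cdot\rangle_N$ converge to $\bar T$, and that $e^{\ve\LL_N}$ converges in norm to the compact operator $e^{\ve\LL}$. Since $B\approx\hat h$, it follows that
$$\|\av_l\xi(\tau)-\theta\|_{L^1}\le X_\tau+\big\|\bar T+e^{\ve\LL}\big((P^N_{\tau-\ve})'(h)-\bar T\big)-\theta\big\|_{L^1}+o(1).$$
By compactness of $e^{\ve\LL}$, the second term passes to the limit $N\to\infty$. We then let $\ve\to0$. Lemma \ref{lem:repl} removes $X_\tau$, and $\bar T+e^{\ve\LL}(\theta_{\tau-\ve}-\bar T)$ tends to $\theta_\tau$ in $L^2([s,t]\times[0,1])$. We obtain, almost surely,
$$\big|P_t(h)-P_s(h)-(t-s)\mc H(\theta,h)\big|\le\int_s^t\big(\eta+C_\eta\|\theta_\tau-\theta\|_{L^1}\big)d\tau .$$

This holds simultaneously for all $s<t$, all rational $\eta>0$ and all $\theta$ in a countable set which is $L^1$-dense among the profiles with values in $[T_-/2,2T_+]$. By Lebesgue differentiation, for almost every $t$ and all these $\eta,\theta$,
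$$|\partial_tP_t(h)-\mc H(\theta,h)|\le\eta+C_\eta\|\theta_t-\theta\|_{L^1}.$$
Let $\theta\to\theta_t$, using Lemma \ref{lem:H}, and then $\eta\to0$. This gives (\ref{eq:HJt}) almost surely, first for rational combinations $h$ of the $\phi_i$ and then for all $h$ by continuity.

By Proposition \ref{prop:uniq}, $P_t$ is almost surely the deterministic series $P$ defined by (\ref{eq:rec}). The choice $\QQ_N=\PP$ shows that this series solves (\ref{eq:HJ}). Finally, suppose that $\PP(P_0^N\notin\mc N)\ge e^{-C_0N}$ along a subsequence. Taking for $\QQ_N$ the law $\PP$ conditioned on this event contradicts the convergence just proved.
\end{proof}

Consider the complex tube $\{h\,;\,\re h\in\mc U\}$. On it, the matrix $1-\Gamma^{1/2}\hat h\Gamma^{1/2}$ has Hermitian part at least $1-T_+\max(\re h)^+>0$. Thus the functions $N^{-1}\Phi(\hat h,\Gamma)$ are holomorphic in the tube and locally bounded, uniformly in $N$ and $\Gamma$. By Vitali's theorem, along any sequence $\Gamma_N$ whose Taylor series tend to $P$, they converge in the tube together with their derivatives. The limit is an analytic continuation of $P$, which we still denote by $P$.

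Proposition \ref{prop:main} now implies that, for $h\in\mc U$ and continuous $g$,
\begin{equation}
\label{eq:conc}
P_0^N(h)\to P(h),\qquad\frac1{2N}\tr\big(\hat g\,(\Gamma_0^{-1}-\hat h)^{-1}\big)\to\int_0^1g\,P'(h)\,du,
\end{equation}
with superexponentially small probabilities of deviation. The normalized trace is at most $C(h)N^{-1}\sum_x|g(x/N)|$, so $P'(h)$ is indeed a bounded function. The expectation in Theorem \ref{thm:pressure} equals $\EE[e^{NP_0^N(h)}]$, and $P_0^N(h)$ is bounded. So the limit exists and equals $P(h)$. It is convex as a limit of convex functions.

Suppose finally that $\max h>1/T_+$ and, say, $T_\ell=T_+$. Choose $x\in\Lambda_N$ maximizing $h(x/N)$. We have $\langle p_1^2\rangle_N=T_+-\mc J_N/\lambda\to T_+$. By (\ref{eq:bounds}), for large $N$ the diagonal entry of $\Gamma_0^{-1}$ at $p_1$ is smaller than $h(x/N)$ with positive probability. The clocks $1,\dots,x-1$ may then ring in this order in an arbitrarily short time. By stationarity, the same inequality holds with positive probability for the entry at $p_x$. On this event $\Gamma_0^{-1}-\hat h$ is not positive, and the Gaussian integral diverges. \qed

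\subsection{Proof of Theorem \ref{thm:LDP}}

The constant function $h=\beta$ gives exponential tightness and the compactness of the level sets of $\mc F$. Item (i) then follows from Theorem \ref{thm:pressure} by Chebyshev's inequality and the usual covering of compact sets (\cite{DZ}, Theorem 4.5.3).

For the lower bounds assume $T_\ell=T_+$, the other case being symmetric. For $\varphi\in C_c^\infty(0,1)$ let $z_\varphi$ be the sound wave $p_x=-r_x=\varphi(x/N)$.

\begin{lem}
\label{lem:wave}
In case (a) with $\lambda=1$ we have $\frac1{2N}\EE[z_\varphi\cdot\Gamma_0^{-1}z_\varphi]\to T_+^{-1}\int\varphi^2$.
\end{lem}

\begin{proof}
Take $\omega=k/N$ in (\ref{eq:green}), where now $\rho\to0$. The vector $(i\omega-A)^{-1}b_0$ has coordinates $p_y$ and $-r_y$ equal to $2^{-1/2}e^{-iky/N}+o(1)$. By Plancherel's theorem and Fatou's lemma,
$$\liminf_{N\to\infty}\frac{z_\varphi\cdot\Pi_0z_\varphi}{2N}\ge\frac1{2\pi}\int_\RR\Big|\int_0^1\varphi(u)e^{-iku}du\Big|^2dk=\int_0^1\varphi^2=\lim_{N\to\infty}\frac{|z_\varphi|^2}{2N}.$$
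Since $\bar\Gamma\ge T_+\Pi_0$ by (\ref{eq:mean}), the claim follows from (\ref{eq:bounds}).
\end{proof}

Let $h\in\mc U$. Take $\varphi=0$ in general, and $\varphi$ arbitrary in the setting of (iii). Let $\tilde\mu_N$ be the mixture over $\Gamma_0$ of the Gaussian measures with mean $z_\varphi$ and covariance $\Sigma=(\Gamma_0^{-1}-\hat h)^{-1}$. The conditional variance of $\langle\pi^N,g\rangle$ is $O(1/N)$. So by (\ref{eq:conc}), $\pi^N\to(P'(h)+\varphi^2)du$ in $\tilde\mu_N$-probability. By convexity, the entropy of $\tilde\mu_N$ relative to $\mu_N$ is at most
$$\EE\big[\tfrac12\tr(\hat h\Sigma)-\Phi(\hat h,\Gamma_0)+\tfrac12z_\varphi\cdot\Gamma_0^{-1}z_\varphi\big].$$
Set $\nu=\varphi^2du$. The entropy inequality gives, for any open set $O$ containing $P'(h)du+\nu$,
\begin{equation}
\label{eq:cost}
\liminf_{N\to\infty}\frac1N\log\mu_N(\pi^N\in O)\ge-\Big\{\int_0^1hP'(h)\,du-P(h)+\frac{\langle\nu,1\rangle}{T_+}\Big\}.
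\end{equation}
With $\nu=0$ this proves (\ref{eq:lower}) on $P'(\mc U)$. In the setting of (iii), (\ref{eq:cost}) extends by density to all $\nu\in\mc M^+$.

\textit{Proof of (iii).} Let $\pi\in O$ with $\mc F(\pi)<\infty$. Let $V$ be the space of continuous piecewise linear functions on a finite grid. If the grid is fine enough, every positive measure which is close enough to $\pi$ as a linear form on $V$ belongs to $O$. For small $\eta>0$, let $h$ maximize
$$\langle\pi,h\rangle-P(h)-\tfrac\eta2\|h\|^2_{L^2}\qquad\text{over }h\in V,\ h\le1/T_+-\eta .$$
Comparison with $h=0$ gives $\eta\|h\|_{L^2}^2\le2\mc F(\pi)$, so $\eta h\to0$ as $\eta\to0$. The Lagrange multipliers define a positive measure $\nu$, carried by the grid points where $h=1/T_+-\eta$, such that $P'(h)du+\nu=\pi-\eta h\,du$ on $V$. Thus $\langle\nu,1\rangle$ stays bounded, and $P'(h)du+\nu\in O$ for small $\eta$. The bracket in (\ref{eq:cost}) equals
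$$\langle\pi,h\rangle-P(h)-\eta\|h\|_{L^2}^2+\eta\langle\nu,1\rangle\le\mc F(\pi)+C\eta .$$
Letting $\eta\to0$ gives (\ref{eq:lower}).

\textit{End of the proof of (ii).} By (\ref{eq:adm}) and approximation in $L^1$, (\ref{eq:lower}) holds for $\theta=P'(h)$ whenever $h\in L^\infty$ is small. The map $P'$ is analytic from a ball of $L^\infty$ to $L^\infty$, and $P'(0)=\bar T$. By the inverse function theorem, it suffices to show that its derivative $2P_2$ at $0$ is invertible on $L^\infty$. It is injective, because (\ref{eq:bounds}) gives $2P_2(h,h)\ge T_-^2\|h\|_{L^2}^2$.

Write $T=T^N$ and $Y=STS^*-T$. For $h\in\mc V$ and $K$ as in Lemma \ref{lem:K}, expanding the square gives
$$\tr(KT)^2=\tr(h^NY)^2+2\tr\big((h^N)^2TY\big)-2\tr(T^2h^NK).$$
We have $\frac1{4\pi}\int K_{xx}d\omega=(\mc Kh^N)_x$, and $\frac1{4\pi}\int Y_{xx}d\omega=(\mc KT)_x=0$ on $\Lambda_N$. The positive measures $\frac{\sqrt N}{4\pi}\sum_{x,y}\int|Y_{xy}|^2d\omega\,\delta_{(x/N,y/N)}$ have bounded mass $2\sqrt N\mc E_N(T)$. Let $\varsigma$ be a limit point. Since $T\to\bar T$ uniformly, (\ref{eq:trace}) yields
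$$\mc H_2(\bar T,h)=\frac12\iint h(u)h(v)\,\varsigma(du,dv)-\int_0^1\bar T^2h\,\LL h\,du.$$
View $\varsigma$ as a bounded operator from $C[0,1]$ to measures. Then (\ref{eq:rec}) reads
\begin{equation}
\label{eq:hess}
2P_2=\bar T^2+\int_0^\infty e^{t\LL}\,\varsigma\,e^{t\LL}\,dt .
\end{equation}
The embedding in $C^{1/4}$ gives $\|f\|_{L^\infty}^3\le C\mc E(f)\|f\|_{L^2}$ on $H^{3/4}_0$. By the spectral theorem and duality, $e^{t\LL}$ therefore maps measures to $C[0,1]$ with norm at most $Ct^{-2/3}e^{-ct}$. It is also a compact contraction from $L^\infty$ to $C[0,1]$. So the integral in (\ref{eq:hess}) is a compact operator on $L^\infty$. As $\bar T\ge T_-$, the Fredholm alternative concludes the proof. \qed

\appendix

\section{Action of the generator on the log-determinant}

\begin{lem}
\label{lem:gen}
Let $\|B\|\le2\beta$, $T_-\le\Gamma\le T_+$ and $m_x=v_x\cdot\Sigma w_x$. Then $j_x=-2m_x+O(|w_x|^2)$ and
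$$\mc G\Phi(B,\Gamma)=\frac12\tr\big((\Sigma-\bar\Gamma)\mc LB\big)+\sum_x\lambda_x\xi_x\,w_x\cdot\Sigma w_x+O\Big(\sum_{x\in\Lambda_N}\big(m_x^2+|w_x|^3\big)\Big).$$
The first term on the right is the mean of $L_NQ_B$ under the Gaussian measure of covariance $\Sigma$.
\end{lem}

\begin{proof}
Denote this mean by $E_\Sigma$. The last claim follows from (\ref{eq:LQ}) and $\langle L_NQ_B\rangle_N=0$. Between rings the Gaussian law evolves with the generator $L_N^0$ obtained by removing the exchanges. Hence
$$\frac d{dt}\Phi=E_\Sigma\big[e^{-Q_B}L_N^0e^{Q_B}\big]=E_\Sigma[L_N^0Q_B]+\sum_{x\notin\Lambda_N}\lambda_xT_x\,w_x\cdot\Sigma w_x .$$
For $x\in\Lambda_N$ we have $Q_B(\sigma_xz)-Q_B(z)=-2(v_x\cdot z)(w_x\cdot z)$. A two dimensional Gaussian integral gives
$$j_x=\log E_\Sigma\big[e^{-2(v_x\cdot z)(w_x\cdot z)}\big]=-\tfrac12\log\big[(1+2m_x)^2-4\xi_x\,w_x\cdot\Sigma w_x\big].$$
Since $\|\Sigma\|\,|w_x|\le1/7$, the last bracket is at least $3/7$. Therefore
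$$j_x=-2m_x+2\xi_x\,w_x\cdot\Sigma w_x+2m_x^2+O(|w_x|^3).$$
Multiply by $\gamma=\lambda_x/2$ and sum over $x$. The terms $-2\gamma m_x$ complete $E_\Sigma[L_N^0Q_B]$ to $E_\Sigma[L_NQ_B]$.
\end{proof}

\section{Proof of Lemmas \ref{lem:H}, \ref{lem:dir} and \ref{lem:K}}
\label{app:B}

\subsection{The scattering matrix}
In this subsection the oscillators are relabeled $1,\dots,N'$ and the channels $0,\dots,N'$, where $N'=N+2M$. Let $s=i\omega\ne0$, and let $\Delta$ be the discrete Neumann Laplacian. The equation $(s-A)z=b\bu$ means that $p=sq$ and
\begin{equation}
\label{eq:wave}
\big[s^2-(1+\gamma s)\Delta+(\lambda s+\kappa)\mathbf 1_{\{1,N'\}}\big]q=b\bu .
\end{equation}
Define $\zeta$ by $\zeta+\zeta^{-1}-2=s^2/(1+\gamma s)$ and $|\zeta|<1$, and set
$$\rho=\frac{1-\zeta-\varpi}{1-\zeta+\varpi\zeta},\qquad\varpi=\frac{\lambda s+\kappa}{1+\gamma s}.$$
The denominator of $\rho$ does not vanish. Otherwise $q_y=\zeta^y$ would solve the homogeneous equation on a half-line, which is impossible: multiply by $\bar q$, sum, and take the imaginary part.

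The function $\zeta^{-y}(1+\rho\zeta^{2y-1})$ solves the homogeneous equation except at the right end. The Green function of (\ref{eq:wave}) is the product of this solution and its mirror image, divided by $1+\gamma s$ times their Wronskian. Let
$$\alpha_0=\sqrt{2\lambda}\,(1+\rho\zeta),\qquad\alpha_x=\sqrt{2\gamma}\,(1-\zeta)(1-\rho\zeta^{2x})\quad(x\ge1),$$
$$\mathsf d=\frac{s}{(1+\gamma s)(1-\zeta^2)(1-\rho^2\zeta^{2N'})}.$$
For $\bu=\delta_x$ and $y>x$ we find
\begin{equation}
\label{eq:green}
p_y=\mathsf d\,\alpha_x\,\zeta^{y-x}\big(1+\rho\zeta^{2(N'-y)+1}\big),\qquad S_{xy}=\pm\,\mathsf d\,\alpha_x\,\alpha_{N'-y}\,\zeta^{y-x},
\end{equation}
with the minus sign only for $y=N'$. The momenta at $y\le x$ follow by mirror symmetry.

Near $s=0$ the functions $\zeta$ and $\rho$ are analytic with real coefficients, and
$$\zeta=e^{-i\omega-\gamma\omega^2/2+O(\omega^3)},\qquad\rho=\rho_0+O(\omega),\qquad|\rho|^2=R+O(\omega^2).$$
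Here $\rho_0=\frac{1-\lambda}{1+\lambda}$ if $\kappa=0$, and $\rho_0=-1$ if $\kappa>0$. Away from $\omega=0$, $\rho$ is bounded and $|\zeta|\le1-c$.

Let $|\omega|\le1$. Then $|\alpha_x|\le C|\omega|$, unless $x=0$ and $\kappa=0$. The factor $|1-\rho^2\zeta^{2N'}|$ is at least $c$ if $\kappa=0$, and at least $c\min(1,N'\omega^2)$ if $\kappa>0$. Consequently, if $x\ne y$ and $m\in\{0,1,2\}$ is the number of ends among $x,y$,
\begin{equation}
\label{eq:Sbound}
|S_{xy}|^2\le\begin{cases}C(\omega^2+1/N')^{2-m}\,e^{-c\omega^2|x-y|},&|\omega|\le1,\\C\omega^{-2}e^{-c|x-y|},&|\omega|\ge1.\end{cases}
\end{equation}
Integration gives $c_{xy}\le C|x-y|^{m-5/2}$.

We claim that $c_{xy}\ge c|x-y|^{-5/2}$ for bonds $x<y$. Let $0<\omega<\omega_0(y-x)^{-1/2}$ with $\omega_0$ small. Then
$$|S_{xy}|\ge c\,\omega^2\,|1-\rho\zeta^{2x}|\,|1-\rho\zeta^{2(N'-y)}|.$$
If $\kappa=0$ the last two factors are bounded below. If $\kappa>0$, consider the argument of $-\rho\zeta^{2x}$, which vanishes at $\omega=0$. For $x$ larger than some $x_0$ its derivative lies in $[-3x,-x]$, and for $x\le x_0$ it stays in $[-1,1]$. So it is within $\eta$ of $\pi$ modulo $2\pi$ for a proportion at most $C\eta$ of these $\omega$. Both factors are thus bounded below on half of the interval, and the claim follows.

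Finally $c_{01}=c_{N'-1,N'}\ge c$, since for small fixed $\omega\neq0$ the entry $S_{01}$ has a non-zero limit as $N'\to\infty$.

\subsection{Proof of Lemma \ref{lem:dir}}
For an interval $I\subset\Lambda_N$, the lower bound on the conductances gives $|I|^{-2}\sum_{x,y\in I}(g_x-g_y)^2\le C|I|^{1/2}\mc E_N(g)$. Comparing averages over nested intervals of dyadic lengths, and using $c_{01},c_{N-1,N}\ge c$, we get
\begin{equation}
\label{eq:morrey}
|g_x-g_y|^2\le C\,\big|\tfrac{x-y}N\big|^{1/2}\sqrt N\,\mc E_N(g),\qquad0\le x,y\le N .
\end{equation}

Next we identify the limit of the conductances. Take $\omega=k/\sqrt N$, and bonds $x=[Nu]<y=[Nv]$. In cases (a) and (b), with $\epsilon(u)=e^{-(a+2ik\sqrt N)u}$, formula (\ref{eq:green}) gives
$$N^2|S_{xy}|^2=e^{-a(v-u)}\,\frac{a|1-\rho_0\epsilon(u)|^2\;a|1-\rho_0\epsilon(1-v)|^2}{|1-R\,\epsilon(1)|^2}+o(1).$$
If $x$ is an end, one power of $N$ disappears and $a|1-\rho_0\epsilon(u)|^2$ is replaced by $1-R$. The same holds for $y$.

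For almost every $(u,v)$ the numbers $u$, $1-v$, $1$ are rationally independent. By Weyl's theorem, in the integral over $k$ the three phases may then be averaged independently. The three squared moduli in the formula are thereby replaced by $1+Re^{-2au}$, $1+Re^{-2a(1-v)}$ and $1-R^2e^{-2a}$. Domination is provided by (\ref{eq:Sbound}). So the rescaled conductances converge almost everywhere to the kernels in (\ref{eq:E}).

In case (c) all the terms containing $\rho$ vanish in the limit. Hence $N^{5/2}c_{xy}\to\int_0^\infty a^2e^{-a(v-u)}\frac{dk}{2\pi}$ for all real $u<v$. The ends contribute $O(M^{-1/2})=o(N^{-1/2})$ to $\mc E_N(g)$ if $g$ is bounded and constant on each bath. Integrating over the exterior variables gives (\ref{eq:E}) with $R=0$.

By dominated convergence, $\sqrt N\mc E_N(\varphi)\to\mc E(\varphi)$ for smooth $\varphi$ on $[0,1]$, extended by its boundary values. By Fatou's lemma, $\liminf\sqrt N\mc E_N(g^N)\ge\mc E(g)$ whenever $g^N\to g$ uniformly. Now $g^N$ minimizes $\sqrt N\mc E_N(g)-\frac2N\sum_xf_x^Ng_x$ among functions with the given exterior values. By (\ref{eq:morrey}) its rescaled energy is bounded and the sequence is equicontinuous. Since smooth competitors are dense, every limit point is the minimizer $g$, and $\sqrt N\mc E_N(g^N)\to\mc E(g)$. The last claim follows by expanding the square, the cross term being $-\frac2N\sum_xf^N_x\varphi(x/N)$. \qed

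\subsection{Proof of Lemmas \ref{lem:H} and \ref{lem:K}}
Every $R\in[0,1]$ occurs in case (a) or (b), so we take $M=0$. For a function $g$ of the channels let $K_g=S^*gS-g=S^*(gS-Sg)$. Then
\begin{equation}
\label{eq:Kg}
\|K_g\|\le2\max|g|,\qquad\frac1{4\pi}\int_\RR|K_g\delta_x|^2d\omega=\sum_yc_{xy}(g_y-g_x)^2 .
\end{equation}
In particular $\frac1{4\pi}\int\|K_g\|_2^2d\omega=2\mc E_N(g)$. So the forms $\frac{\sqrt N}{4\pi n}\int\tr(K_{h_1}\theta\cdots K_{h_n}\theta)d\omega$ and their symmetrizations satisfy (\ref{eq:Hbound}), with $\sqrt N\mc E_N$ in place of $\mc E$.

\textit{Step 1: bounds for smooth functions.} Let $h\in C_c^\infty(0,1)$, $K=K_h$ and $\omega=k/\sqrt N$. Summing (\ref{eq:Sbound}) against $(h_x-h_y)^2\le C|x-y|^2/N^2$ gives
\begin{equation}
\label{eq:dom}
\|K\|_2^2\le\frac C{1+k^2},\qquad[\delta_x]^2\le CN^{-3/2}\quad(x\in\Lambda_N).
\end{equation}
Fix $k\ne0$. By (\ref{eq:green}), when $x$ moves to the next bond the entry $(h_y-h_x)S_{yx}$ changes by $O(N^{-3/2})$ if $y$ is a bond, and by $O(N^{-1})$ if $y$ is an end. Thus $\sum_{x=1}^{N-2}|K(\delta_{x+1}-\delta_x)|^2=O(1/N)$. By dominated convergence in $k$, the assertions of Lemma \ref{lem:K} (i) hold for $K_h$.

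\textit{Step 2: traces for smooth functions.} We show that, for continuous $\theta$ and $n\ge2$,
\begin{equation}
\label{eq:trace}
\lim_{N\to\infty}\frac{\sqrt N}{4\pi n}\int_\RR\tr(K\theta)^n\,d\omega=\mc H_n(\theta,h).
\end{equation}
The integrand is even in $\omega$, so we take $k>0$. Let $z=(s-A)^{-1}b\bu$. The total tension in the bond $y$ is $\tau_y=(1+\gamma s)r_y-\sqrt{2\gamma}\,\bu_y$, and we have $sr_y=p_{y+1}-p_y$ and $sp_y=\tau_y-\tau_{y-1}$. As $s$ is imaginary,
$$|(S\bu)_y|^2-|\bu_y|^2=2\re\big(\bar p_{y+1}\tau_{y+1}-\bar p_y\tau_y\big).$$
Set $\psi_y=(p_y-\tau_y)/\sqrt2$ and $\psi_{2N-y}=(p_y+\tau_y)/\sqrt2$, which are linear forms in $\bu$. Summation by parts gives
\begin{equation}
\label{eq:flux}
\bu^*K\bu=\sum_y(h_y-h_{y-1})\big(|\psi_y|^2-|\psi_{2N-y}|^2\big).
\end{equation}

On the part of (\ref{eq:green}) proportional to $\zeta^{\pm y}$ we have $\tau_y=\mp(1+O(\omega))p_y$. The coefficient of $\bu_y$ in $\tau_y=\tau_{y-1}+sp_y$ is $O(N^{-1/2})$. Expanding $(1-\rho^2\zeta^{2N})^{-1}$ in a geometric series, we therefore obtain
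$$\psi_m=\sum_{j<m}\iota_j\,\rho_0^{\#(\ZZ\cap(j/N,m/N))}\,e^{-(i\omega+\frac a{2N})(m-j)}\,\bu_{\bar j},$$
up to a linear form of norm $o(1)$, locally uniformly in $k>0$. Here $j$ runs over $\ZZ$ and $\bar j$ is the distance from $j$ to $2N\ZZ$. The sequence $\iota$ is $2N$-periodic. It equals $\pm\sqrt\gamma\,s$ for $0<\pm j<N$, and $\sqrt{1-R}$ on $N\ZZ$.

By (\ref{eq:flux}), $\tr(K\theta)^n$ is a cyclic sum of products of the covariances $\sum_x\theta_x\psi_m(\delta_x)\overline{\psi_{m'}(\delta_x)}$, with weights $N^{-1}h'(m/N)+O(N^{-2})$. Each covariance is a sum over pairs $j,j'$ with $j'\equiv\pm j$ modulo $2N$. The pairs with $j'\equiv-j\notin N\ZZ$ carry the factor $e^{2i\omega j}$, and contribute $o(1)$ by the Riemann--Lebesgue lemma. With $u=m/N$ and $u'=m'/N$, the other pairs give
$$\epsilon_m\bar\epsilon_{m'}\sum_{l\in\ZZ}\mathsf G_k(u,u'+2l)\,e^{2ik\sqrt Nl}+o(1),$$
where $\epsilon_m=\pm e^{-i\omega m}$, with the minus sign if $\rho_0<0$ and $m>N$. The factors $\epsilon_m$ cancel in the cyclic product.

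Now integrate over $k$ in a compact interval of $(0,\infty)$. By the Riemann--Lebesgue lemma only the terms with $l_1+\dots+l_n=0$ survive. Since $\mathsf G_k(u+2,v+2)=\mathsf G_k(u,v)$, their sum is the inner integral of (\ref{eq:Hn}). By (\ref{eq:dom}) the traces, and hence this inner integral, are bounded by $C/(1+k^2)$. This proves (\ref{eq:trace}).

The last constant depends on $\theta$ only through $\|\theta\|_{L^\infty}$. For fixed $k$, the inner integral is continuous in $\theta$ for bounded $L^1$ convergence. So the bound $C/(1+k^2)$ extends to all bounded $\theta$, and $\mc H_n(\cdot,h)$ is continuous by dominated convergence. The estimate (\ref{eq:Hbound}) follows from its discrete version, and it extends the continuity to $h\in H_0^{3/4}$. Lemma \ref{lem:H} is proved.

\textit{Step 3: functions in $\mc V$.} Let $h\in\mc V$. By Lemma \ref{lem:dir} we can choose $\varphi\in C_c^\infty(0,1)$ with $\lim_N\sqrt N\mc E_N(h^N-\varphi)$ arbitrarily small. Since $K_g$ is linear in $g$, (\ref{eq:Kg}) transfers Step 1 and (\ref{eq:trace}) from $K_\varphi$ to $K=K_{h^N}$. This gives (i). For (ii) we expand the logarithm, the series being dominated thanks to the discrete version of (\ref{eq:Hbound}). It remains to treat the term $n=1$. Let $T^N$ be the $\mc K$-harmonic function on $\Lambda_N$ with boundary values $T_\ell,T_r$. By Lemma \ref{lem:dir} this term is
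$$\sqrt N\sum_x\theta_x(\mc Kh^N)_x=\frac1N\sum_{x\in\Lambda_N}(\theta_x-T^N_x)(\LL h)(\tfrac xN)\longrightarrow\int_0^1(\theta-\bar T)\,\LL h\,du .$$
\qed

\section{Proof of Lemma \ref{lem:relax}}
\label{app:C}

\textit{Step 1.} Let $1_p$ and $1_r$ be the projections on momenta and stretches. Assume that $\|G\|\le C$ and $\mc D(G)=o(N)$, and let $X=G-\hat g$. We have $Gv_x=g_xv_x+w_x$ on $\Lambda_N$, and $v_x\cdot v_{x+1}=-\frac12$ for adjacent bonds. The symmetry of $G$ then gives $|g_{x+1}-g_x|\le2(|w_x|+|w_{x+1}|)$. So the discrete gradient of $g$ is $\approx0$, and $\sum_{x\in\Lambda_N}|Xv_x|^2=o(N)$.

The matrix $2\sum_{x\in\Lambda_N}v_xv_x^T$ is minus the Neumann Laplacian on the momenta. It has at most $C\eta N+1$ eigenvalues below $\eta^2$. Since $X$ is bounded, it follows that $X1_p\approx0$.

By (\ref{eq:L}), $\mc LG\approx XJ-JX$, and hence $1_r(\mc LG)1_p\approx1_rX1_rJ1_p$. The matrix $J1_pJ^T$ is, up to bounded rank, minus a discrete Laplacian on the stretches. So the same spectral argument shows that
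\begin{equation}
\label{eq:oneblock}
\mc D(G)=o(N)\ \text{ and }\ 1_r(\mc LG)1_p\approx0\quad\Longrightarrow\quad G\approx\hat g .
\end{equation}
This proves (i), because $2\mc D(G)\le\|G\|_2\|\mc LG\|_2$.

\textit{Step 2.} For (ii), consider an arbitrary sequence $f=f^N$. Let $G_t=e^{t\mc L}G$ and $g_x(t)=v_x\cdot G_tv_x$ on $\Lambda_N$. Here $\mc K$ acts on $\Lambda_N$ with zero exterior values. We say ``for most $t$'' when a relation holds uniformly outside a proportion $o(1)$ of the interval $[0,\ve N^{3/2}]$.

By (\ref{eq:diss}), $\mc D(G_t)=o(N)$ for most $t$. By Step 1, $Y_t=1_rG_t1_p\approx0$ for most $t$. The operator $\mc L$ is bounded for $\|\cdot\|_2$ uniformly in $N$. So for every $\eta>0$,
$$\|\dot Y_t\|_2\le\eta^{-1}\big(\|Y_t\|_2+\|Y_{t+\eta}\|_2\big)+C\eta\sqrt N .$$
Thus $\dot Y_t\approx0$ for most $t$, and (\ref{eq:oneblock}) gives $G_t\approx\hat g(t)$ for most $t$.

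Let $\tilde g_x(t)=\frac12\tr(\Pi_xG_t)$ for $x\in\Lambda_N$. By Lemma \ref{lem:loc} these numbers are bounded. Moreover, for symmetric $X$,
$$\sum_{x\in\Lambda_N}\big(\tr\Pi_xX\big)^2\le\sum_{x\in\Lambda_N}\tr\Pi_x\,\tr(\Pi_xX^2)\le C\|X\|_2^2 .$$
Together with the second part of Lemma \ref{lem:loc}, this gives $\tilde g(t)\approx\chi*g(t)\approx g(t)$ for most $t$.

From $A\Pi_x+\Pi_xA^T=-b_xb_x^T$, (\ref{eq:L}) and (\ref{eq:Bf}) we get the exact relations
$$\partial_t\tilde g=\mc Kg,\qquad\tilde g(0)=\tfrac12f+\tfrac1{4\gamma}\mc Kf .$$
Therefore
$$\tilde g(t)-e^{t\mc K}\tilde g(0)=\int_0^t\mc Ke^{(t-s)\mc K}\big(g(s)-\tilde g(s)\big)\,ds .$$
In an eigenbasis of $\mc K$ the right side is a convolution with kernels of $L^1$ norm one. Its norm in $L^2(dt;\ell^2)$ is thus at most that of $g-\tilde g$. Since $\|\mc Ke^{t\mc K}\|\le1/t$, we conclude that $G_t\approx\hat f_t$ for most $t$, where $f_t=\frac12e^{t\mc K}f$.

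\textit{Step 3.} Let $t_1=\ve N^{3/2}$ and $0<\eta<1/2$. Choose $t\in[(1-\eta)t_1,t_1]$ with $G_t\approx\hat f_t$. By (\ref{eq:L}) and (\ref{eq:Bf}),
$$\mc LB[f_t]=2\sum_{x\in\Lambda_N}(\mc Kf_t)_x\,v_xv_x^T,\qquad\text{so}\qquad\|\mc LB[f_t]\|_2\le C\sqrt N/t_1 .$$
By (i), $B[f_t]\approx\hat f_t\approx G_t$. Since $e^{(t_1-t)\mc L}$ is a contraction, $\|G_{t_1}-\hat f_t\|_2\le(C\eta+o(1))\sqrt N$. Finally $|f_t-f_{t_1}|\le C\eta\sqrt N$, and $\eta$ is arbitrary. \qed

\end{document}
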